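\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]

\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\Sy}{\mathfrak{S}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\tb}{\textbf}

\begin{document}
\sloppy

\begin{center}
{\LARGE Nongeodesic embeddings of ball quotients}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{1pc}

\noindent \tb{Abstract}\;
We construct a compact quotient of the complex 2-ball which is embedded as a complex submanifold in a finite volume quotient of the complex 5-ball, and which is not totally geodesic. This gives a negative answer to Siu's embedding problem for ball quotients of finite volume, even when the source is compact. The target has cusps, and the case in which both manifolds are compact is not decided.

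The surface lies over the Veronese surface defined by Klein's seven conics. Its branches are separated in a congruence cover by a monodromy invariant sublattice, which comes from the lines of the Fano plane.

The same construction embeds a nonarithmetic ball quotient as a closed complex submanifold of an arithmetic one.

\vspace{1pc}

\noindent \tb{MS classification:} 32H02, 32Q30, 22E40, 53C24

\vspace{1pc}

1. Embedding criterion

2. Klein surface

\quad\quad 2.1 Seven conics

\quad\quad 2.2 Resolvent

3. Uniformization

\quad\quad 3.1 Charts

\quad\quad 3.2 Equivariant immersion

4. Nongeodesic embeddings

\quad\quad 4.1 Monodromy

\quad\quad 4.2 Embedding theorem

5. Proof of Proposition \ref{iso}

\begin{center}
\tb{\large Introduction}
\end{center}

A submanifold of a homogeneous space which is intrinsically a copy of the flat model tends to be a standard one when its codimension is small. Thus a proper holomorphic map between unit balls $\B^n\to\B^N$, $n\geq2$, which is $C^2$ up to the boundary is equivalent to a linear map if $N\leq 2n-2$ [Fa][Hu]. At $N=2n-1$ the Whitney map appears, and for $n\geq 3$ it is the only other possibility [HJ]. Wang [Wa] obtained a local version of this classification from the structure equations of a CR flat submanifold in a sphere.

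There is a global counterpart of this question, in which invariance under a lattice takes the place of boundary regularity. Siu asked in 1984 whether a holomorphic embedding between compact ball quotients of dimensions $2\leq n<N$ must be totally geodesic [Si], see also [KM]. Cao and Mok proved this for $N\leq 2n-1$, even for immersions [CM], and To extended their theorem to proper immersions between quotients of finite volume [To]. In higher codimension, total geodesy of a compact source is known when the tangent sequence splits [Mk], or when the normal bundle is a sum of line bundles [Du]. Neither result requires the target to be compact. For arithmetic quotients there is also a criterion in terms of totally geodesic divisors [BMSU].

The purpose of this paper is to show that a restriction on the codimension is necessary, even for embeddings. The main result, \tb{Theorem \ref{main}}, is that
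\emph{there is a holomorphic embedding of a compact ball quotient surface in a five dimensional ball quotient of finite volume which is not totally geodesic.}
The same theorem gives a second example:
\emph{a nonarithmetic ball quotient surface is a closed complex submanifold of an arithmetic ball quotient.}
Both targets are noncompact. Siu's question is therefore answered in the finite volume setting of [To], and in the compact source setting of [Mk][Du], while its original form with a compact target remains open.

The construction is as follows. The simple group of order 168 permutes seven quadratic forms in three variables. The values of these forms, together with $\infty$, are eight points of $\PP^1$, and two of them collide exactly along Klein's 21 lines. The plane with these lines is uniformized by $\B^2$, and the space of eight points by $\B^5$. The two uniformizations ramify at matching rates, so that the Veronese map lifts to an immersion $\B^2\to\B^5$.

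The main difficulty is injectivity. The isotropy groups of the target are much larger than those of the source, and they produce several branches of the surface through one point. These branches can be separated in a finite cover only if the monodromy group of the surface misses the extra isotropy. We show that it already does so modulo 4. The reason is that the monodromy preserves a second lattice, defined by the lines of the Fano plane.

In \tb{Section 1}, we give a criterion for an equivariant immersion to descend to an embedding. \tb{Section 2} contains the algebra of the seven conics. In \tb{Section 3}, the two uniformization theorems are recalled and the immersion is constructed. The invariant sublattice is introduced in \tb{Section 4}, where \tb{Theorem \ref{main}} is reduced to a statement on isotropy groups, \tb{Proposition \ref{iso}}. This statement is proved in \tb{Section 5}.

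Several ingredients are borrowed. The conics and their resolvent are due to Klein [Kl]. Producing maps between ball quotients from maps between moduli spaces goes back to Mostow, see [Tol][De1], and Deroin and March\'e used it to answer Siu's companion question on surjective maps [DeM]. Polynomials of degree 7 whose monodromy preserves a Fano plane are studied in [CC]. Our sublattice is the analogue, for cyclic covers, of the isogeny of hyperelliptic Jacobians which Smith derived from them [Sm]. The monodromy formula \eqref{mc} is a case of the middle convolution of Katz [Ka][DR].

A \emph{ball quotient} will mean the quotient of $\B^n$ by a torsion free lattice in $\PU(n,1)$. Other lattices may have torsion. Throughout the paper $p$ is $3$ or $4$, and
\[ w=\frac12-\frac1p,\qquad q=e^{2\pi \mathrm{i}/p},\qquad t=-q=e^{-2\pi \mathrm{i} w},\qquad \OO=\mathbb{Z}[q]. \]
Each of $t$ and $t^7$ generates the group of units of $\OO$.

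\section{Embedding criterion}

Let $\Gamma\subset\PU(n,1)$ and $\Lambda\subset\PU(N,1)$ be lattices, and let $F:\B^n\to\B^N$ be a holomorphic map which is equivariant for a homomorphism $\rho:\Gamma\to\Lambda$. Isotropy groups are denoted by subscripts.

\begin{lemma}\label{crit}
Let $\Lambda_0\subset\Lambda$ be a torsion free normal subgroup of finite index, and set $\Gamma_0=\rho^{-1}(\Lambda_0)$. Suppose that

\textnormal{(a)} $F$ is an immersion,

\textnormal{(b)} the induced map $\B^n/\Gamma\to\B^N/\Lambda$ is injective and proper,

\textnormal{(c)} $\rho(\Gamma)\Lambda_0\cap\Lambda_{F(x)}=\rho(\Gamma_x)$ for every $x\in\B^n$.

\noindent Then $\Gamma_0$ is a torsion free lattice, and $F$ induces a closed holomorphic embedding $f:\B^n/\Gamma_0\to\B^N/\Lambda_0$.
\end{lemma}

\emph{Proof.}\; An element $\gamma\in\Gamma_0$ of finite order fixes a point $x$ and has $\rho(\gamma)=1$. Since $F$ is injective near $x$, we get $\gamma=1$. Thus $f$ is an immersion of manifolds, and it is proper by (b).

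Suppose $F(x')=\lambda F(x)$ with $\lambda\in\Lambda_0$. By (b), $x'=\gamma x$ for some $\gamma\in\Gamma$. Then $\rho(\gamma)^{-1}\lambda$ fixes $F(x)$, and by (c) it equals $\rho(\gamma')$ for some $\gamma'\in\Gamma_x$. Hence $\gamma\gamma'\in\Gamma_0$ and $x'=\gamma\gamma'x$. $\square$

\section{Klein surface}

\subsection{Seven conics}

Let $G=\mathrm{GL}(3,\FF_2)$. It acts doubly transitively on the seven nonzero vectors of $\FF_2^3$, and we regard it as a subgroup of the symmetric group $\Sy_7$. Its 21 involutions are the transvections, each of which is a product of two disjoint transpositions. Let $\hh\subset\C^7$ be the space of vectors with coordinate sum zero, and let $V$ be an irreducible complex representation of $G$ of dimension 3. We use the following classical facts [Kl][ST][El].

\tb{A}. $\hh$ is irreducible, and $S^2V\simeq\hh$. An element of order 7 has eigenvalues $\zeta,\zeta^2,\zeta^4$ on $V$ for a primitive seventh root of unity $\zeta$.

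\tb{B}. For each involution $g$, the map $-g$ is a reflection of $V$. These reflections generate $\widehat G=\{\pm1\}\times G$, whose ring of invariants is a polynomial ring with generators of degrees $4,6,14$.

\tb{C}. The 21 corresponding lines in $\PP^2=\PP(V)$, called \emph{mirrors}, meet only in 28 triple points and 21 quadruple points. Each mirror contains four points of each kind. The involutions whose mirrors pass through a point of multiplicity $m=3,4$ generate a dihedral group of order $2m$.

By \tb{A}, there is a $G$-equivariant quadratic map
\[ Q=(Q_1,\dots,Q_7):V\to\hh \]
whose components span the quadratic forms on $V$. It induces a Veronese embedding $\nu:\PP^2\to\PP^5=\PP(\hh)$.

For $s\in\PP^2$, let $m=m(s)$ be the number of mirrors through $s$, and let $R_s\subset G$ be generated by their involutions. For $m=3$ this is the stabilizer of a nonincident point and line in the Fano plane, and for $m=4$ it is the stabilizer of a flag. Its orbits with more than one element thus have sizes
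\begin{equation}\label{sizes}
(2,2)\ \mbox{ if } m=1,\qquad (3,3)\ \mbox{ if } m=3,\qquad (4,2)\ \mbox{ if } m=4.
\end{equation}
A \emph{cluster} at $s$ is a maximal set of at least two indices for which the coordinates of $\nu(s)$ are equal. Let $\Sigma_s\subset\Sy_7$ be the product of the symmetric groups of the clusters.

\begin{lemma}\label{conics}
Each pair $\{i,j\}$ is interchanged by exactly two involutions of $G$, and $Q_i-Q_j$ is a product of equations of their mirrors. The clusters at $s$ are the orbits \eqref{sizes}. If $m\geq3$, the differences $Q_i-Q_j$ within any cluster of size $m$ include two with independent differentials at $s$.
\end{lemma}

\emph{Proof.}\; The 21 involutions interchange two pairs each, and $G$ is transitive on the 21 pairs. So each pair belongs to two involutions. On the mirror of $g$ we have $Q(a)=Q(-a)=Q(ga)=gQ(a)$. The nonzero quadratic form $Q_i-Q_j$ therefore vanishes on both mirrors. This proves the first two assertions.

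At a triple point there are six incidences between mirrors and colliding pairs, and there are six such pairs. So each difference vanishes on just one mirror through $s$. At a quadruple point there are eight incidences and seven pairs. The one pair with two incidences is $R_s$-invariant, and hence it is the cluster of size 2. In either case the differences within a cluster of size $m$ vanish simply at $s$. Two of them with a common index vanish on different mirrors through $s$, for the two pairs of an involution are disjoint. $\square$

\subsection{Resolvent}

Identify $\hh/\Sy_7$ with the space $\mathcal P$ of polynomials $z^7+c_2z^5+\dots+c_7$. For $a\in V$ set
\[ P_a(z)=\prod_{i=1}^7\,(z-Q_i(a)),\qquad \A=\{\,P_a\;|\;a\in V\,\}\subset\mathcal P. \]

\begin{lemma}\label{res}
The map $a\mapsto P_a$ embeds $V/\widehat G$ in $\mathcal P$, with $c_2,c_3,c_7$ as global coordinates. Its image $\A$ is stable under the addition of constants. The induced map
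\[ \bar\nu:\PP^2/G\to\PP^5/\Sy_7 \]
is injective, and the stabilizer of $\nu(s)$ in $\Sy_7$ is $G_s\Sigma_s$.
\end{lemma}

\emph{Proof.}\; Diagonalize an element of order 7 on $V$, and number the indices so that it permutes them cyclically. The six quadratic monomials carry its six nontrivial characters. Each of them occurs in the $Q_j$, since these span. For suitable coordinates $a_1,a_2,a_3$ and a suitable primitive seventh root of unity $\zeta$, we thus have
\[ Q_j\equiv\zeta^ja_1^2+\zeta^{-j}a_1a_2+\zeta^{-2j}a_1a_3 \mod (a_2,a_3)^2. \]
Modulo the same ideal,
\[ \sum Q_j^2\equi 14\,a_1^3a_2,\qquad \sum Q_j^3\equiv 21\,a_1^5a_3, \]
while $\sum Q_j^7\equiv 7a_1^{14}$ mod $(a_2,a_3)$. These three power sums have independent differentials at $(1,0,0)$. Their degrees are $4,6,14$, so they generate the invariants of $\widehat G$ by \tb{B}. The coefficients $c_4,c_5,c_6$ have degree less than 14, and hence they are polynomials in $c_2,c_3$. By Newton's identities, $c_2,c_3,c_7$ also generate the invariants. This proves the assertions on $\A$.

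Suppose $\nu([a'])=\sigma\,\nu([a])$ with $\sigma\in\Sy_7$. Rescale $a'$ so that $Q(a')=\sigma Q(a)$. Then $P_{a'}=P_a$, and hence $a'=\pm ga$ for some $g\in G$. Moreover $g^{-1}\sigma$ fixes the vector $Q(a)$, that is, it lies in $\Sigma_{[a]}$. The remaining assertions follow. $\square$

\section{Uniformization}

\subsection{Charts}

Give the weight $w$ to each of seven points of $\PP^1$, and the weight $2-7w$ to an eighth. The weights are
\[ \tfrac16\,(1,1,1,1,1,1,1,5)\ \mbox{ if } p=3,\qquad \tfrac14\,(1,1,1,1,1,1,1,1)\ \mbox{ if } p=4, \]
and they satisfy Mostow's half integrality condition. A configuration is \emph{stable} if every set of coincident points has total weight less than 1. Let $\mathcal M$ be the manifold of stable configurations modulo $\mathrm{PGL}(2,\C)$. Let $\Omega\subset\mathcal M$ be the open set where the eighth point differs from the others. Placing that point at $\infty$ identifies $\Omega$ with the set of points of $\PP(\hh)$ that have fewer than $1/w$ equal coordinates.

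\begin{theorem}\label{dm}\textnormal{[DM][Mo][Lo]}\;
There is an arithmetic, noncocompact lattice $\Lambda\subset\PU(5,1)$ with $\B^5/\Lambda\simeq\mathcal M/\Sy_7$. Over $\Omega/\Sy_7$, the projection from $\B^5$ ramifies to order $p$ over the divisor where two coordinates are equal, and over no other divisor. Its multivalued inverse is given by the periods $\int P(z)^{-w}dz$ between the roots of $P\in\mathcal P$, and $\Lambda$ is their projective monodromy group.
\end{theorem}

Let $S=\PP^2$ if $p=3$. If $p=4$, let $S$ be the complement in $\PP^2$ of the quadruple points.

\begin{theorem}\label{chl}\textnormal{[CHL][De2][DPP]}\;
There is a lattice $\Gamma\subset\PU(2,1)$ with $\B^2/\Gamma\simeq S/G$. The projection from $\B^2$ ramifies to order $p$ over the image of the mirrors, and over no other curve. $\Gamma$ is cocompact if $p=3$, and nonarithmetic if $p=4$.
\end{theorem}

By \eqref{sizes}, $\nu(S)\subset\Omega$. Hence $\bar\nu$ restricts to a map
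\begin{equation}\label{coarse}
\bar\nu:\B^2/\Gamma\to\B^5/\Lambda.
\end{equation}
It is injective by \tb{Lemma \ref{res}}. It is also proper. This is clear for $p=3$, and for $p=4$ the omitted points go to strictly semistable configurations, which lie at infinity in $\mathcal M$.

A \emph{chart} at a point of $S/G$ or $\Omega/\Sy_7$ is a finite map germ from $(\C^d,0)$ onto a neighborhood of the point, with the ramification along divisors specified in the two theorems. Any two charts at a point are isomorphic. Indeed, a component of their normalized fiber product is unramified in codimension one over each of them, and a ball minus an analytic set of codimension at least two is simply connected. The projections from $\B^2$ and $\B^5$ may therefore be replaced locally by any convenient charts.

Such charts are provided by Shephard groups. Let $R$ be one of the Coxeter groups of rank $r$ in the table below. Let $R(p)$ be the complex reflection group with the same braid relations, whose generators have order $p$.
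\[
\begin{array}{c|c|c|c|c}
R & p & R(p) & |R(p)| & h\\ \hline
A_1 & 3,\,4 & \mathbb Z/p & p & p/2\\
A_2 & 3 & G_4 & 24 & 2\\
A_2 & 4 & G_8 & 96 & 4\\
B_2 & 3 & G_5 & 72 & 3\\
A_3 & 3 & G_{25} & 648 & 3
\end{array}
\]
The degrees of the basic invariants of $R(p)$ are $h$ times those of $R$. By [OS], there is a weighted homogeneous isomorphism $\C^r/R(p)\simeq\C^r/R$ that identifies the discriminants. The resulting map $\C^r\to\C^r/R$ is Galois with group $R(p)$, and it ramifies exactly over the discriminant, to order $p$. If it sends $u$ to the class of $\xi$, then by homogeneity
\begin{equation}\label{rate}
|\xi|\asymp|u|^{h},
\end{equation}
meaning that the ratio lies between two positive constants.

Near $s\in S$, the group $R_s$ acts on $S$ as the Coxeter group $1$, $A_1$, $A_2$, or $B_2$. Near $\nu(s)$, the group $\Sigma_s$ acts on $\Omega$ as a product of groups of type $A$, one for each cluster. The germs $S/R_s\to S/G$ and $\Omega/\Sigma_s\to\Omega/\Sy_7$ are unramified in codimension one. So products of the maps above with identity maps give charts at $s$ and at $\nu(s)$.

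For $x\in\B^2$ over $s$ and $y\in\B^5$ over $\nu(s)$, let $\Gamma^{\circ}_x\subset\Gamma_x$ and $\Lambda^{\circ}_y\subset\Lambda_y$ be the subgroups generated by complex reflections. They are the Galois groups of the charts over $S/R_s$ and $\Omega/\Sigma_s$. Using \tb{Lemma \ref{res}},
\begin{equation}\label{quot}
\Gamma_x/\Gamma^{\circ}_x\simeq G_s/R_s,\qquad \Lambda_y/\Lambda^{\circ}_y\simeq G_s\Sigma_s/\Sigma_s.
\end{equation}

\emph{Remark.}\; The table gives a numerical check of \tb{Theorem \ref{chl}}. The orbifold Chern numbers of $S/G$, multiplied by 168, are
\begin{align*}
c_1^2&=4^2, & c_2&=80-126\cdot\tfrac23+28\cdot\tfrac{6}{24}+21\cdot\tfrac{8}{72}=\tfrac{16}{3} &&\mbox{if } p=3,\\
c_1^2&=(\tfrac{15}{2})^2, & c_2&=80-126\cdot\tfrac12+28\cdot\tfrac{6}{96}=\tfrac{75}{4} &&\mbox{if } p=4.
\end{align*}
In both cases $c_1^2=3c_2$.

\subsection{Equivariant immersion}

\begin{proposition}\label{imm}
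The map \eqref{coarse} lifts to a holomorphic immersion $F:\B^2\to\B^5$, which is equivariant for a homomorphism $\rho:\Gamma\to\Lambda$. For every $x\in\B^2$, $\rho$ is injective on $\Gamma_x$, and
\begin{equation}\label{prod}
\Lambda_{F(x)}=\rho(\Gamma_x)\,\Lambda^{\circ}_{F(x)}.
\end{equation}
\end{proposition}

\emph{Proof.}\; \emph{Step 1.} We first find immersive local lifts at the points $s$ with $m\leq 1$. If $m=0$, then $S$ and $\Omega$ are themselves charts, and $\nu$ is such a lift.

Let $m=1$. Take coordinates $(\xi,\eta)$ on $S$ in which the involution is $\xi\mapsto-\xi$. Take coordinates $z_1,\dots,z_5$ on $\Omega$ in which the two transpositions of $\Sigma_s$ change the signs of $z_1$ and $z_2$ respectively. By equivariance and \tb{Lemma \ref{conics}}, $\nu$ has the form
\[ z_j=\xi\,f_j(\xi^2,\eta)\quad(j=1,2),\qquad z_j=f_j(\xi^2,\eta)\quad(j=3,4,5), \]
with $f_1,f_2$ nowhere zero. The charts are $\xi^2=u^p$ and $z_j^2=v_j^{\,p}$, $j=1,2$. A lift is given by
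\[ v_j=u\,f_j(u^p,\eta)^{2/p}\quad(j=1,2),\qquad z_j=f_j(u^p,\eta)\quad(j=3,4,5). \]
Along $u=0$ it sends $\partial/\partial u$ to a vector not tangent to $v_1=v_2=0$. It sends $\partial/\partial\eta$ to a nonzero vector tangent to this locus, since $\nu$ immerses the mirror. So it is an immersion.

\emph{Step 2.} By \tb{Lemma \ref{res}}, a general point of $\nu(S)$ has trivial stabilizer. Hence two lifts on a connected open set differ by a unique element of $\Lambda$. The points of $\B^2$ with $m\geq3$ form a discrete set, whose complement is simply connected. The local lifts thus continue to a single lift $F$ on this complement. By Hartogs' theorem and the maximum principle, $F$ extends to a map $\B^2\to\B^5$. For $\gamma\in\Gamma$, the lift $F\circ\gamma$ equals $\rho(\gamma)\circ F$ for a unique $\rho(\gamma)\in\Lambda$, and this defines $\rho$.

\emph{Step 3.} Let $m\geq3$. The group $R_s$ and the symmetric group of a cluster of size $m$ have the same exponent $h$ in the table. They are both $A_2$ when $m=3$, and they are $B_2$ and $A_3$ when $m=4$, $p=3$.

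Let $u$ be the coordinate in the chart of the source, and $\xi$ a corresponding point of $S$, both centered at the given point. Let $\xi'$ be the component of $\nu(\xi)$ in the reflection representation of a cluster of size $m$. \tb{Lemma \ref{conics}} gives $|\xi'|\geq c\,|\xi|$ for some $c>0$. Applying \eqref{rate} on both sides, we get
\[ |F(u)|\geq c'\,|u| \]
in the chart of the target, with $c'>0$. Hence $dF$ is injective at $u=0$, and $F$ is an immersion everywhere.

\emph{Step 4.} Since $F$ is injective near $x$, $\rho$ is injective on $\Gamma_x$. Normalize the two charts so that $F$ covers $\nu:S/R_s\to\Omega/\Sigma_s$. Suppose $\gamma\in\Gamma_x$ induces the class of $g\in G_s$ in \eqref{quot}. Then the automorphism of $\Omega/\Sigma_s$ induced by $\rho(\gamma)$ agrees with $g$ along the image of $\nu$. A general point of this image has trivial stabilizer, so the two are equal. Thus $\rho(\Gamma_x)$ maps onto the second quotient in \eqref{quot}, which proves \eqref{prod}. $\square$

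\section{Nongeodesic embeddings}

\subsection{Monodromy}\label{mono}

We recall the standard description of $\Lambda$ by the Burau representation [DM][Mc]. Let $\mathcal P'\subset\mathcal P$ and $\A'\subset\A$ be the sets of polynomials with simple roots. For $P\in\mathcal P'$, consider the locally finite first homology of $\C-P^{-1}(0)$ with coefficients in the complex local system spanned by the branches of $P^{-w}$. An oriented arc joining two roots, together with a branch along it, defines a class. These classes span a free $\OO$-module $L$ of rank 6, and the edges of any tree on the seven roots form a basis.

The braid group $\pi_1(\mathcal P',P)$ acts on $L$. The half twist about an arc $e$ acts as a reflection of order $p$,
\[ \sigma v=v+\varphi(v)\,e,\qquad \varphi:L\to\OO,\qquad \varphi(e)=q-1, \]
and $\varphi$ vanishes on arcs disjoint from $e$. If two arcs $e_1,e_2$ have just one endpoint in common, then
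\begin{equation}\label{adj}
\varphi_1(e_2)\,\varphi_2(e_1)=-q.
\end{equation}

Let $\widetilde\Lambda\subset\mathrm{GL}(L)$ be the image of the braid group. A choice of a point of $\B^5$ over $P$ identifies $\Lambda$ with $\widetilde\Lambda$ modulo scalars, and it places $\B^5$ in the projectivized dual of $L\otimes\C$. Define
\[ \Lambda_0=\mbox{ the image in $\Lambda$ of }\ \{\,\lambda\in\widetilde\Lambda\;|\;\lambda\equiv1 \bmod 4\,\}. \]
This normal subgroup of finite index does not depend on the choices. It is torsion free by Minkowski's lemma.

Now take a general $P\in\A'$, and a point $F(x_0)$ over it. Let $\Delta\subset\widetilde\Lambda$ be the image of $\pi_1(\A',P)$. The map from $\A'$ to the complement of the mirrors in $S/G$ is a $\C^*$-bundle away from finitely many points. Hence the image of $\Delta$ in $\Lambda$ is $\rho(\Gamma)$.

By \tb{Lemma \ref{conics}}, the discriminant of $P_a$ is a constant times $\delta^2$, where the invariant $\delta$ is the product of the squares of the equations of the mirrors. The discriminant of $P-c$ has degree 6 in $c$, with constant leading coefficient. So $\delta$ is a cubic with constant leading coefficient on the lines $\{P-c\}\subset\A$. For general $P$ it has three distinct roots $b_1,b_2,b_3$. These are the critical values of $P$, and by \eqref{sizes} each $P-b_k$ has two double roots.

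Join $0$ to the $b_k$ by simple paths $\gamma_k$ which meet only at $0$. By the theorem of Zariski and van Kampen, $\pi_1(\A',P)$ is generated by the three loops $P-c$ in which $c$ follows $\gamma_k$, turns once around $b_k$, and returns. The $k$-th loop permutes the roots by an involution $\tau_k\in G$, and $\tau_1,\tau_2,\tau_3$ generate $G$. The set $P^{-1}(\gamma_k)$ contains two disjoint arcs $e_k,e_k'$, which join the two pairs interchanged by $\tau_k$. The loop acts on $L$ as the product
\[ g_k=\sigma_k\sigma_k' \]
of their half twists. We write $\varphi_k,\varphi_k'$ for the corresponding linear forms. The six arcs connect the seven roots, so they form a tree.

Fix a branch of $c^{-w}$ on each $\gamma_k$, and use its pull back by $P$ on everything lying over $\gamma_k$. For $\mu\in\OO^7$, let $[\mu]_k$ be the sum of the seven lifts of $\gamma_k$, the lift from the $i$-th root having coefficient $\mu_i$. When $\mu\in(1-\tau_k)\OO^7$, this is a cycle in the span of $e_k,e_k'$. There are integers $n_{jk}$ such that, for $\mu\in(1-\tau_j)\OO^7$,
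\begin{equation}\label{mc}
g_k[\mu]_j=
\begin{cases}
[\mu]_j+t^{n_{jk}}\,[(\tau_k-1)\mu]_k & \mbox{if } j\ne k,\\
t\,[\tau_k\mu]_k & \mbox{if } j=k.
\end{cases}
\end{equation}

To see this, carry the cycles of $P-c$ along as $c$ runs through the loop. For $j\ne k$, the path $\gamma_j$ is dragged into a path which retraces the loop, passes by $0$, and continues along $\gamma_j$. In locally finite homology we may pull this path into $0$ and flatten the loop onto $\gamma_k$. The lift of $\gamma_j$ from the $i$-th root is then preceded by a path over $\gamma_k$ from the root $\tau_k(i)$ to the $i$-th root. The branch on this path is pulled back from the $c$-plane, so it differs from the fixed one by a power of $t$ independent of $i$. For $j=k$, the ends of each arc are interchanged, and the argument of $P-c$ on the arc increases by $2\pi$.

Let $M\subset\OO^7$ be the module of vectors with coordinate sum zero. Since the arcs form a tree, the rule $\partial[\mu]_k=\mu$ defines an isomorphism $\partial:L\to M$.

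Let $K\subset\FF_2^7$ be the space of linear forms on $\FF_2^3$, regarded as functions on the seven nonzero vectors. It is $G$-invariant of dimension 3, and its nonzero elements are the indicator functions of the complements of the lines of the Fano plane. The indicator function $\kappa_k$ of the four points moved by the transvection $\tau_k$ belongs to $K$, and
\begin{equation}\label{code}
(\tau_k-1)K=\{0,\kappa_k\},\qquad \partial(e_k+e_k')\equiv\kappa_k \bmod 2.
\end{equation}
As $\partial$ is an isomorphism, $\kappa_1,\kappa_2,\kappa_3$ form a basis of $K$.

Let $M^*\subset M$ be the $G$-invariant submodule of vectors whose reduction mod 2 lies in $K\otimes\OO/2\OO$. Set
\begin{equation}\label{sub}
L^*=\partial^{-1}M^*=\Big\{\,\sum_{k=1}^3\,(u_ke_k+u_k'e_k')\;\Big|\;u_k\equiv u_k' \bmod 2\ \mbox{ for all } k\,\Big\}.
\end{equation}

\begin{lemma}\label{lat}
\textnormal{(a)} $\Delta$ contains the scalar $t$, and it acts irreducibly on $L\otimes\C$.

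\textnormal{(b)} $\Delta$ preserves $L^*$.

\textnormal{(c)} Let $p=4$ and $\varpi=1-t$. If an element of $\Delta$ acts trivially on $L/\varpi L$, then it acts trivially on $L^*/\varpi L^*$.

\textnormal{(d)} No nontrivial power of $\sigma_k$ or $\sigma_k'$ preserves $L^*$.
\end{lemma}

\emph{Proof.}\; (a) Let $P=P_a$. The path $e^{\mathrm{i}\theta}a$, $0\leq\theta\leq\pi$, gives a loop in $\A'$ along which the roots make a full turn. It acts as the scalar $t^7$, and $t$ is a power of $t^7$.

Let $E\ne0$ be an invariant subspace. It is not pointwise fixed, so $(g_k-1)E\neq0$ for some $k$, and $E$ contains a nonzero class $[\mu]_k$. By \eqref{mc}, the span of all $\mu$ such that $[\mu]_j\in E$ for some $j$ is $G$-invariant. Since $\hh$ is irreducible, $\partial E=\hh$.

(b) By \eqref{sub}, $L^*$ is spanned by classes $[\mu]_j$ with $\mu\in M^*$. Since $M^*$ is $G$-invariant, the right side of \eqref{mc} then lies in $L^*$.

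(c) By \eqref{mc}, $\partial g_kv-\tau_k\partial v$ lies in $\varpi M$ for $v\in L$, and in $\varpi M^*$ for $v\in L^*$. So a word in the $g_k$ acts on both quotients as the same word in the $\tau_k$. The claim follows, for $G$ acts faithfully on $M/\varpi M$.

(d) There is a $j$ with $(\tau_k-1)\kappa_j=\kappa_k$, and necessarily $j\neq k$. Set $v=e_j+e_j'\in L^*$. By \eqref{mc} and \eqref{code}, $\varphi_k(v)\equiv t^{n_{jk}}$ mod 2. Now
\[ \sigma_k^nv-v=(1+q+\dots+q^{n-1})\,\varphi_k(v)\,e_k, \]
and for $0<n<p$ the coefficient is not divisible by 2. By \eqref{sub}, this vector is not in $L^*$. The same argument applies to $\sigma_k'$. $\square$

\subsection{Embedding theorem}

\begin{proposition}\label{iso}
For every $x\in\B^2$,
\[ \rho(\Gamma)\Lambda_0\cap\Lambda_{F(x)}=\rho(\Gamma_x). \]
\end{proposition}

The proof is given in \tb{Section 5}. Set
\[ X=\B^2/\rho^{-1}(\Lambda_0),\qquad Y=\B^5/\Lambda_0. \]

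\begin{theorem}\label{main}
For $p=3$ and for $p=4$, the spaces $X$ and $Y$ are smooth ball quotients of finite volume, and $F$ induces a closed holomorphic embedding $f:X\to Y$. The image is not contained in any proper totally geodesic complex submanifold of $Y$. In particular $f$ is not totally geodesic.

In both cases $Y$ is arithmetic and noncompact. If $p=3$, then $X$ is compact. If $p=4$, then $X$ is nonarithmetic.
\end{theorem}

\emph{Proof.}\; The three hypotheses of \tb{Lemma \ref{crit}} are \tb{Proposition \ref{imm}}, the properties of the map \eqref{coarse}, and \tb{Proposition \ref{iso}}. So $f$ is a closed embedding of manifolds.

If $f(X)$ were contained in a proper totally geodesic complex submanifold, the linear span of $F(\B^2)$ would be a proper subspace of the dual of $L\otimes\C$. This span is invariant under $\Delta$, contrary to \tb{Lemma \ref{lat}}(a). The last assertions follow from \tb{Theorem \ref{dm}} and \tb{Theorem \ref{chl}}. $\square$

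\begin{corollary}
There is a closed connected smooth complex surface $Z\subset\B^5$, contained in no affine hyperplane, such that the universal cover of $Z$ is $\B^2$ and a discrete group of automorphisms of $\B^5$ acts freely and cocompactly on $Z$.
\end{corollary}

\emph{Proof.}\; Let $p=3$, and take the component $Z=F(\B^2)$ of the inverse image of $f(X)$ in $\B^5$, with its stabilizer in $\Lambda_0$. $\square$

\emph{Remark.}\; The failure of total geodesy can be measured. Let $C\subset X$ be a compact curve lying over a general line in $\PP^2$. The orbifold canonical classes of the source and the target have degrees $42w-3$ and $2(42w-6)$ on this line. The K\"ahler forms $\omega_X,\omega_Y$ of equal holomorphic sectional curvature represent the same multiple of $K_X/3$ and of $K_Y/6$. Hence
\[ \frac{\int_Cf^*\omega_Y}{\int_C\omega_X}=\frac{14w-2}{14w-1}, \]
which is $\frac14$ for $p=3$ and $\frac35$ for $p=4$. For a totally geodesic embedding the ratio is 1.

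\section{Proof of Proposition \ref{iso}}

\noindent \tb{Proposition \ref{iso}}\;
\emph{For every $x\in\B^2$, $\rho(\Gamma)\Lambda_0\cap\Lambda_{F(x)}=\rho(\Gamma_x)$.}

\vspace{0.5pc}

Let $x$ lie over $s=[a]\in S$. By \eqref{prod}, it suffices to show that
\[ \rho(\Gamma)\Lambda_0\cap\Lambda^{\circ}_{F(x)}\subset\rho(\Gamma_x). \]
If $m=0$, then $\Lambda^{\circ}_{F(x)}$ is trivial. So assume $m\geq1$.

In the construction of \tb{Section \ref{mono}}, take $x_0$ close to $x$ and $P$ close to $P_a$. By \eqref{sizes}, the discriminant of $P_a-c$ vanishes at $c=0$ to order $2r$, where $r=1$ if $m=1$, and $r=2$ if $m=3,4$. Thus exactly $r$ of the critical values of $P$ are close to $0$. Number these first, and choose their paths short. The arcs $e_k,e_k'$ with $k\leq r$ then lie in small discs around the clusters, and they form a spanning tree of each cluster.

The half twists about these arcs generate the local fundamental group of $\mathcal P'$ at $P_a$, which is the product of the braid groups of the clusters. Let $H\subset\widetilde\Lambda$ be its image. Since $H$ is generated by at most four reflections, it fixes a nonzero vector and contains no nontrivial scalar. So it maps isomorphically onto $\Lambda^{\circ}_{F(x)}$. Let $D\subset H\cap\Delta$ be the image of the local fundamental group of $\A'$ at $P_a$. It contains $g_k$ for $k\leq r$, and it maps isomorphically onto $\rho(\Gamma^{\circ}_x)\simeq\Gamma^{\circ}_x$.

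Let $\widehat\Delta$ be the group of elements of $\widetilde\Lambda$ that are congruent mod 4 to an element of $\Delta$. As $\Delta$ contains all scalar units, $\widehat\Delta$ is the full inverse image of $\rho(\Gamma)\Lambda_0$. Since $4L\subset2L^*$, parts (b) and (c) of \tb{Lemma \ref{lat}} hold for $\widehat\Delta$ as well. We shall prove
\begin{equation}\label{goal}
\widehat\Delta\cap H=D.
\end{equation}

\emph{Case $m=1$.}\; Every element of $H$ has the form $g_1^l\sigma_1^n$. If it lies in $\widehat\Delta$, then $\sigma_1^n$ preserves $L^*$, and $\sigma_1^n=1$ by \tb{Lemma \ref{lat}}(d). This gives \eqref{goal}.

\emph{Case $m=3$.}\; Label the arcs so that $e_1,e_2$ belong to one cluster and $e_1',e_2'$ to the other. Then $H=H_1\times H_2$, where $H_1=\langle\sigma_1,\sigma_2\rangle$ and $H_2=\langle\sigma_1',\sigma_2'\rangle$. The group $D$ contains $g_1,g_2$, so it projects onto both factors. Hence $\widehat\Delta\cap H_1$ is normal in $H_1$, and it is enough to show that it is trivial.

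Set $L_1=\OO e_1+\OO e_2$. By \eqref{adj}, the determinant of the map $(\varphi_1,\varphi_2):L_1\to\OO^2$ is
\begin{equation}\label{det}
(q-1)^2+q=
\begin{cases}
-2q & \mbox{if } p=3,\\
-q & \mbox{if } p=4.
\end{cases}
\end{equation}
Let $\Pi$ be the projection of $L\otimes\C$ onto $L_1\otimes\C$ along $\ker\varphi_1\cap\ker\varphi_2$. The group $H_1$ is trivial on this kernel, and it acts on $L_1\otimes\C$ as $G_4$ or $G_8$. Its center consists of the scalars of order dividing 2 or 4, with quotient the alternating or the symmetric group on four letters respectively.

Every nontrivial normal subgroup of $H_1$ contains the element
\[ \iota=1-2\Pi, \]
which is $-1$ on $L_1$. This is clear for a central subgroup. The image of a noncentral one in $\mathrm{PGL}(2,\C)$ contains a Klein four group, and lifts of two distinct involutions of that group have commutator $-1$. It remains to show that $\iota\notin\widehat\Delta$.

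Let $p=4$. Since \eqref{det} is a unit, $\Pi L\subset L_1$, and $\iota$ acts trivially on $L/\varpi L$. On the other hand
\[ (\iota-1)(e_1+e_1')=-2e_1. \]
This is not in $\varpi L^*$, because $2$ is a unit times $\varpi^2$ and $\varpi e_1\notin L^*$. By \tb{Lemma \ref{lat}}(c), $\iota\notin\widehat\Delta$.

Let $p=3$, and suppose $\iota$ preserves $L^*$. By \eqref{sub},
\[ 2\,\Pi L^*\subset L^*\cap(L_1\otimes\C)=2L_1, \]
so that $\Pi L^*\subset L_1$. The forms $\varphi_1,\varphi_2$ factor through $\Pi$, and by \eqref{det} they are linearly dependent mod 2 on $L_1$. They are thus dependent on
\[ W=L^*/2L\subset L/2L, \]
a vector space of dimension 3 over $\OO/2\OO=\FF_4$. So there is a nonzero $v\in W$ on which $\varphi_1,\varphi_2,\varphi_3$ all vanish. The vector
\[ (g_k-1)v=\varphi_k(v)\,e_k+\varphi_k'(v)\,e_k' \]
lies in $W$, and \eqref{sub} gives $\varphi_k'(v)=\varphi_k(v)=0$. Hence $v$ is fixed by $\Delta$. But $\Delta$ contains the scalar $t$, and $t\neq1$ in $\FF_4$. This contradiction proves \eqref{goal}.

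\emph{Case $m=4$.}\; Here $p=3$. From the table in \tb{Section 3.1},
\[ |H|=648\cdot3,\qquad |D|=72,\qquad [H:D]=27. \]
Since $D$ preserves $W=L^*/2L$, the size of the $H$-orbit of the subspace $W$ divides 27. We show that it is at least 12.

Two of the three arcs in the cluster of size 4 lie over the same path, and so they are disjoint. After relabeling, these three arcs form a chain $e_1,e_2,e_1'$, and $e_2'$ joins the cluster of size 2. The subspace $U\subset L/2L$ spanned by $e_1,e_2,e_1'$ is $H$-invariant, and by \eqref{sub}
\[ \ell=W\cap U=\FF_4\,(e_1+e_1'). \]
The powers of $\sigma_1$ carry $\ell$ to the three lines $\FF_4\,(c\,e_1+e_1')$, $c\in\FF_4^{\times}$. By \eqref{adj}, $\varphi_2(e_1)$ is a unit, so $\varphi_2$ is nonzero on at least one of these lines. Then $\sigma_2$ moves that line out of the span of $e_1,e_1'$. Thus the $H$-orbit of $\ell$ has at least 4 elements.

The stabilizer of $\ell$ contains the stabilizer of $W$. It also contains $\sigma_2'$, whose powers carry $W$ to three distinct subspaces by \tb{Lemma \ref{lat}}(d). So the orbit of $W$ has at least $4\cdot3$ elements, and hence exactly 27. The stabilizer of $W$ in $H$ is therefore $D$. Since $\widehat\Delta$ preserves $W$, this proves \eqref{goal}. $\square$

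\vspace{2pc}

\begin{center}
\tb{\large References}
\end{center}

\noindent [BMSU] Baldi, G.; Miller, N.; Stover, M.; Ullmo, E., Rich representations and superrigidity, arXiv:2402.03601

\noindent [CC] Cassou-Nogu\`es, P.; Couveignes, J.-M., Factorisations explicites de $g(y)-h(z)$, Acta Arith. 87 (1999), 291--317

\noindent [CHL] Couwenberg, W.; Heckman, G.; Looijenga, E., Geometric structures on the complement of a projective arrangement, Publ. Math. IH\'ES 101 (2005), 69--161

\noindent [CM] Cao, H.-D.; Mok, N., Holomorphic immersions between compact hyperbolic space forms, Invent. Math. 100 (1990), 49--61

\noindent [De1] Deraux, M., Forgetful maps between Deligne-Mostow ball quotients, Geom. Dedicata 150 (2011), 377--389

\noindent [De2] \underline{\quad\quad}, Non-arithmetic lattices and the Klein quartic, J. Reine Angew. Math. 754 (2019), 253--279

\noindent [DeM] Deroin, B.; March\'e, J., Toledo invariants of topological quantum field theories, arXiv:2207.09952

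\noindent [DM] Deligne, P.; Mostow, G. D., Monodromy of hypergeometric functions and non-lattice integral monodromy, Publ. Math. IH\'ES 63 (1986), 5--89

\noindent [DPP] Deraux, M.; Parker, J. R.; Paupert, J., New non-arithmetic complex hyperbolic lattices, Invent. Math. 203 (2016), 681--771

\noindent [DR] Dettweiler, M.; Reiter, S., An algorithm of Katz and its application to the inverse Galois problem, J. Symbolic Comput. 30 (2000), 761--798

\noindent [Du] Du, R., Split normal bundles and rigidity of holomorphic immersions from compact ball quotients, arXiv:2610.24374

\noindent [El] Elkies, N. D., The Klein quartic in number theory, \emph{The Eightfold Way}, MSRI Publ. 35 (1999), 51--101

\noindent [Fa] Faran, J. J., The linearity of proper holomorphic maps between balls in the low codimension case, J. Differential Geom. 24 (1986), 15--17

\noindent [HJ] Huang, X.; Ji, S., Mapping $\B^n$ into $\B^{2n-1}$, Invent. Math. 145 (2001), 219--250

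\noindent [Hu] Huang, X., On a linearity problem for proper holomorphic maps between balls in complex spaces of different dimensions, J. Differential Geom. 51 (1999), 13--33

\noindent [Ka] Katz, N. M., \emph{Rigid local systems}, Ann. of Math. Studies 139 (1996)

\noindent [Kl] Klein, F., Ueber die Transformation siebenter Ordnung der elliptischen Functionen, Math. Ann. 14 (1879), 428--471

\noindent [KM] Koziarz, V.; Mok, N., Nonexistence of holomorphic submersions between complex unit balls equivariant with respect to a lattice and generalizations, Amer. J. Math. 132 (2010), 1347--1363

\noindent [Lo] Looijenga, E., Uniformization by Lauricella functions -- an overview of the theory of Deligne-Mostow, arXiv:math/0507534

\noindent [Mc] McMullen, C. T., Braid groups and Hodge theory, Math. Ann. 355 (2013), 893--946

\noindent [Mk] Mok, N., On holomorphic immersions into K\"ahler manifolds of constant holomorphic sectional curvature, Sci. China Ser. A 48 (2005), suppl., 123--145

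\noindent [Mo] Mostow, G. D., Generalized Picard lattices arising from half-integral conditions, Publ. Math. IH\'ES 63 (1986), 91--106

\noindent [OS] Orlik, P.; Solomon, L., Discriminants in the invariant theory of reflection groups, Nagoya Math. J. 109 (1988), 23--45

\noindent [Si] Siu, Y.-T., Some recent results in complex manifold theory related to vanishing theorems for the semipositive case, \emph{Arbeitstagung Bonn 1984}, Lecture Notes in Math. 1111 (1985), 169--192

\noindent [Sm] Smith, B., Families of explicit isogenies of hyperelliptic Jacobians, Contemp. Math. 521 (2010), 121--144

\noindent [ST] Shephard, G. C.; Todd, J. A., Finite unitary reflection groups, Canad. J. Math. 6 (1954), 274--304

\noindent [To] To, W.-K., Total geodesy of proper holomorphic immersions between complex hyperbolic space forms of finite volume, Math. Ann. 297 (1993), 59--84

\noindent [Tol] Toledo, D., Maps between complex hyperbolic surfaces, Geom. Dedicata 97 (2003), 115--128

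\noindent [Wa] Wang, S. H., 1-rigidity of CR submanifolds in spheres, arXiv preprint (2005)

\end{document}
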